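\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\hnc}{\mathbb H^n_\CC}
\newcommand{\X}{\mathscr X}
\newcommand{\N}{\mathscr N}
\newcommand{\G}{\mathscr G}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\ov}[1]{{\overline{#1}}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Lie}{\operatorname{Lie}}
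\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{A finiteness theorem for congruence hypersurfaces\\
in complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finite volume complex hyperbolic manifold of dimension
$n\geq 2$ which contains infinitely many congruence totally geodesic
complex hypersurfaces is itself a congruence manifold. More precisely,
in any finite quotient of an arithmetic lattice of $\SU(n,1)$, the
congruence kernels of all but finitely many conjugacy classes of
hyperplane stabilisers have the same image as the congruence kernel of
the lattice. For a Picard modular group, this says that almost every
maximal $\CC$-Fuchsian subgroup maps onto a given noncongruence finite
simple quotient. We deduce a Lefschetz theorem with torsion
coefficients for totally geodesic hypersurfaces.
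\end{abstract}

\section{Introduction}

Let $K\subset\CC$ be a CM field and let $n\geq 2$. Let $h$ be a
Hermitian form on $V=K^{n+1}$, of signature $(n,1)$ at the given
embedding and positive definite at the other Archimedean places. Let
$G$ be the algebraic group over $\QQ$ with $G(\QQ)=\SU(V,h)$. Its
arithmetic subgroups $\Ga$ are the lattices {\it of simplest type} in
$\SU(n,1)$. When $n=2$ and $K$ is imaginary quadratic, they are
commensurable with the Picard modular group of $K$.

A vector $v\in V$ with $h(v)>0$ defines a complex hyperplane in the
complex hyperbolic space $\hnc$. The stabiliser $\Delta_v$ in $\Ga$ of
the line $Kv$ acts on this hyperplane with finite covolume. We call it
a {\it hyperplane subgroup}. There are infinitely many $\Ga$-orbits of
such lines, and {\it for almost all $v$} will mean for all but finitely
many of these orbits. In a Picard modular group, the hyperplane
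subgroups are the maximal nonelementary $\CC$-Fuchsian subgroups.
Parkkonen and Paulin \cite{PP1,PP2}, after Chinburg--Stover \cite{CS}
and M\"oller--Toledo \cite{MT}, classified the $\CC$-Fuchsian and the
$\mathbb R$-Fuchsian subgroups of these lattices and found their
arithmetic structures. This paper determines how much of the finite
quotients of $\Ga$ is seen by its hyperplane subgroups.

Fix an $\mathscr O_K$-lattice $\Lambda$ in $V$, and let $\Ga(M)$ be the
group of elements of $G(\QQ)$ which preserve $\Lambda$ and act
trivially on $\Lambda/M\Lambda$. The image of $\Delta_v$ in a congruence
quotient is governed by strong approximation. But $\Ga$ has many other
finite quotients, since it virtually maps onto $\ZZ$ \cite{Kaz,Shi}.
Given a morphism $\rho$ from $\Ga$ to a finite group $\Phi$, let
$$
\Phi_\Ga=\bigcap_{M\geq1}\rho(\Ga\cap\Ga(M))
\qquad\text{and}\qquad
\Phi_v=\bigcap_{M\geq1}\rho(\Delta_v\cap\Ga(M))\;\subset\;\Phi_\Ga\;.
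$$
These are the images of the congruence kernels of $\Ga$ and of
$\Delta_v$. Our main result is the following.

\begin{theo}\label{theo:main}
For every arithmetic subgroup $\Ga$ of $G(\QQ)$ and every morphism
$\rho$ from $\Ga$ to a finite group $\Phi$, we have $\Phi_v=\Phi_\Ga$
for almost all $v$.
\end{theo}

A finite volume complex hyperbolic manifold is {\it congruence} if its
fundamental group is arithmetic and contains the image of a congruence
subgroup of the simply connected algebraic group which defines it.
Bader--Fisher--Miller--Stover \cite{BFMS} and Baldi--Ullmo \cite{BU}
proved that the presence of infinitely many totally geodesic complex
hypersurfaces forces arithmeticity (see \cite{HZ} for a quantitative
version). Theorem \ref{theo:main} allows us to recognise the congruence
manifolds in the same way, although being congruence is not a
commensurability invariant.

\begin{theo}\label{theo:geom}
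A finite volume complex hyperbolic manifold of dimension $n\geq2$ which
contains infinitely many immersed totally geodesic complex
hypersurfaces that are congruence is itself congruence.
\end{theo}

These hypersurfaces have negative normal bundle and their groups have
infinite index, so that the Lefschetz hyperplane theorem does not apply
to them. The Lefschetz properties of Oda \cite{Oda}, Venkataramana
\cite{Ven} and Bergeron--Clozel \cite{BC} restrict a cohomology class
to all the Hecke translates of a subvariety at once. They rest on
harmonic forms, and do not cover torsion classes or nonabelian
quotients. The next result covers both, one hypersurface at a time. We
call a morphism on $\Ga$ {\it congruence} if it is trivial on some
$\Ga\cap\Ga(M)$.

\begin{coro}\label{coro:lefschetz}
Let $\Ga$ be an arithmetic subgroup of $G(\QQ)$.
\begin{enumerate}
\item[(1)] If $\rho$ is a noncongruence morphism from $\Ga$ onto a
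finite simple group $\Phi$, then $\rho(\Delta_v)=\Phi$ for almost all
$v$.
\item[(2)] Let $\ell$ be a prime. For almost all $v$, the kernel of
$H^1(\Ga,\FF_\ell)\to H^1(\Delta_v,\FF_\ell)$ consists of congruence
morphisms. If $\ell$ lies outside a finite set depending only on $\Ga$,
this map is injective for almost all $v$.
\end{enumerate}
\end{coro}

The proof of Theorem \ref{theo:main} goes through characteristic $p$.
Modulo a split prime, a Hecke correspondence has two components, one of
which is the graph of Frobenius. On this one, the two pullbacks of the
cover defined by $\rho$ are isomorphic (Section \ref{sec:hecke}). This
observation comes from Ihara's work on modular curves \cite{Iha}. Our
main step, in Section \ref{sec:hodge}, shows that one hypersurface of
large volume with $\Phi_v=1$ forces this isomorphism to extend to the
other component, and gives the corresponding statement for any
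$\Phi_v$. It uses the Hodge index theorem in a finite cover, an idea
that we borrow from Nori \cite{Nor}. The passage from Hecke invariance
to the congruence property goes back to Serre, Thompson and Berger
\cite{Ber} for $\SL_2(\ZZ)$. We carry it out in Section
\ref{sec:central} by adapting a centrality argument of
Prasad--Rapinchuk \cite{PR3} (see also \cite{Rap}). The results above
are deduced in Section \ref{sec:end}.

The method needs divisors. We do not know whether Theorem
\ref{theo:main} holds for the $\mathbb R$-Fuchsian subgroups of
\cite{PP2}.

\section{Hyperplane subgroups and good primes}
\label{sec:setup}

We start with a reduction. Let $\Ga'$ be a normal subgroup of finite
index of $\Ga(1)$ contained in $\ker\rho$. For the morphism
$\Ga(1)\to\Ga(1)/\Ga'$, the conclusion of Theorem \ref{theo:main} says
that, for $M$ sufficiently divisible, every element of $\Ga(M)$ is the
product of an element of $\Ga(M)$ preserving $Kv$ and an element of
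$\Ga'$. If the product lies in $\Ga$, so does its first factor. It
therefore suffices to treat this morphism. We restrict it to $\Ga(N)$
with $N\geq3$ sufficiently divisible, and we replace $\Phi$ by the
image. Until the end of the proof of Theorem \ref{theo:main}, we thus
assume that $\Ga=\Ga(N)$ and that
\begin{enumerate}
\item[(a)] $\Phi_\Ga=\Phi$,
\item[(b)] $\rho$ is trivial on the centres of the cusp subgroups of
$\Ga$.
\end{enumerate}
Condition (b) can be achieved because $\Ga(1)$ has finitely many cusps,
and it meets the centre of the unipotent radical at each cusp in a
cyclic group generated by a unipotent matrix.

A root of unity congruent to $1$ modulo $N$ is equal to $1$. Hence
$\Ga$ is neat, it contains every unitary automorphism of $\Lambda$
which is trivial modulo $N$, and $\Delta_v$ fixes $v$. Thus $\Delta_v$
is a congruence subgroup of the $\QQ$-group $G_v=\SU(v^\perp)$. Both
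$G$ and $G_v$ satisfy strong approximation \cite[Thm.~7.12]{PlR}.

Let $X=\Ga\backslash\hnc$. We use the following standard facts, for
which we refer to \cite{Kot,Lan,Mum}.
\begin{itemize}
\item The variety $X$ is a connected component of a moduli space of
abelian varieties $A$ with an action of $\mathscr O_K$, a compatible
polarisation and a level $N$ structure. On $X$, we have
$H_1(A,\ZZ)\simeq\Lambda$. The inclusion $K\subset\CC$ occurs in
$\Lie A$ with multiplicity $1$, its conjugate with multiplicity $n$,
and each other embedding with multiplicity $0$ or $n+1$. We denote by
$\omega$ the dual of the summand of rank one.
\item There is a smooth projective toroidal compactification $X^c$ of
$X$, with boundary divisor $\partial$ (empty unless $K$ is quadratic).
The universal abelian scheme extends to a semiabelian scheme over
$X^c$ with an action of $\mathscr O_K$. This extends $\omega$, and
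$K_{X^c}+\partial$ is numerically equivalent to $(n+1)\,\omega$.
\item For some $a\geq1$, the bundle $\omega^{a}$ defines a morphism
from $X^c$ onto the Baily--Borel compactification $X^*\subset\PP^r$.
It is an isomorphism on $X$, and $X^*-X$ is finite.
\end{itemize}
By (b), the morphism $\rho$ defines a connected \'etale $\Phi$-torsor
$P$ over $X^c$.

All these objects are defined over a finite Galois extension
$E\subset\CC$ of $\QQ$ containing $K$. They spread out over
$\mathscr O_E[1/N']$ for some multiple $N'$ of $N$. We choose $N'$ so
that the above properties, and the connectedness of $X^c$ and $P$, hold
in every geometric fibre, and so that $\Lambda$ is self-dual and the
polarisation is principal away from $N'$. A prime $p$ is {\it good} if
it splits completely in $E$, does not divide $N'$, and satisfies
$p>4\,|\Phi|^3$.

Let $w=\omega^n>0$. Let $S_v$ be the quotient by $\Delta_v$ of the
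hyperplane defined by $v$, and let $\delta(v)$ be the degree of
$\omega^{n-1}$ on the closure of its image in $X^c$. By \cite{Mum},
$\delta(v)$ is a fixed multiple of the volume of $S_v$. Finally, let
$$
m(v)=\big[\Lambda:(\Lambda\cap Kv)\oplus(\Lambda\cap v^\perp)\big]\;.
$$

\begin{lemm}\label{lem:volume}
\begin{enumerate}
\item[(1)] For every $R$, we have $\delta(v)>R$ for almost all $v$.
\item[(2)] The number of good primes dividing $m(v)$ is at most
$c_0+\log_2\delta(v)$, with $c_0$ independent of $v$.
\item[(3)] If $p$ is good and does not divide $m(v)$, there exists $M$
prime to $p$ such that $\rho(\Delta_v\cap\Ga(M))=\Phi_v$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) No hyperplane lies in a horoball, so all the $S_v$ meet a fixed
compact subset of $X$. Only finitely many closed orbits of bounded
volume do so, by \cite[Thm.~5.1]{DM}.

\medskip\noindent
(2) By strong approximation, the closure of $\Delta_v$ in $G_v(\Af)$ is
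a product of compact open subgroups $U_p\subset G_v(\QQ_p)$. If $p$ is
good, then $G_v(\QQ_p)$ is a product of copies of $\SL_n(\QQ_p)$.
Suppose moreover that $p$ divides $m(v)$. For some prime $\qq$ of $K$
above $p$, the projection of $\Lambda_\qq$ to $v^\perp$ then contains
$\Lambda_\qq\cap v^\perp$ with a nontrivial cyclic quotient. Since
$n\geq2$, these two lattices are not homothetic. Both are preserved by
$U_p$, which is hence not a maximal compact subgroup.

If there are $t$ such primes, we enlarge $U_p$ at each of them. By
strong approximation, $\Delta_v$ has index at least $2^t$ in a lattice
of $\SU(n-1,1)$. The covolumes of the lattices of this group have a
positive lower bound \cite{KM}, which proves the claim.

\medskip\noindent
(3) The equality holds for some level $Mp^j$ with $M$ prime to $p$.
Here $U_p$ is a product of copies of $\SL_n(\ZZ_p)$. Hence the quotient
of $\Delta_v\cap\Ga(M)$ by $\Delta_v\cap\Ga(Mp^j)$ is generated by
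elements of $p$-power order. It maps onto
$\rho(\Delta_v\cap\Ga(M))/\Phi_v$, whose order is prime to $p$. The
latter group is therefore trivial.
\end{proof}

We will use the {\it Hodge index theorem} in the following form. Let
$\eta$ be a nef class with $\eta^n>0$ on a smooth connected projective
variety of dimension $n$ over an algebraically closed field. Then the
bilinear form on divisors
$$
(B_1,B_2)=B_1\cdot B_2\cdot\eta^{n-2}
$$
is negative semidefinite on the orthogonal complement of $\eta$. In
particular, $(B,B)(\eta,\eta)\leq(B,\eta)^2$ for every divisor $B$.

\section{The Hecke correspondence at a good prime}
\label{sec:hecke}

In this section and the next, we fix a good prime $p$ and an embedding
$\iota:E\to\QQ_p$. Let $\pp$ be the prime of $K$ induced by $\iota$.
Every prime of $K$ above $p$ arises in this way. Let $W$ be the ring of
Witt vectors of $\ov\FF_p$, embedded in $\CC$ compatibly with $\iota$.

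Let $\X$ be the model of $X$ over $\ZZ_p$ given by $\iota$. All special
fibres are taken over $\ov\FF_p$. We denote by $\ov X\subset\ov X^c$
those of $X\subset X^c$, and by $\Fr$ the Frobenius endomorphism of a
variety defined over $\FF_p$. Let $f_j=1+p+\dots+p^{j-1}$.

The $p$-divisible group of $A$ is the product of the groups
$A[\qq^\infty]$ for $\qq$ above $p$. In characteristic $p$, the factor
$\G=A[\pp^\infty]$ has dimension $1$ and height $n+1$, the factor at
$\ov\pp$ is its dual $\G^\vee$, and the other factors are \'etale or
multiplicative. By the Serre--Tate theorem, the deformations of a point
of $\X$ are those of $\G$ (compare with \cite[\S III.4]{HT}).

Let $\X_0$ be the scheme of pairs $(A,J)$, where $A$ is a point of $\X$
and $J\subset A[\pp]$ is a finite flat subgroup of order $p$. Let
$\phi:A\to A'$ be the quotient by the sum of $J$, of its annihilator in
$A[\ov\pp]$, and of the groups $A[\qq]$ for which the $\qq$-part of
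$\Lie A$ has rank $n+1$. This sum is maximal isotropic in $A[p]$, so
that $p$ times the polarisation descends to $A'$. With the level
structure transported by $\phi$, we obtain two maps $q_1(A,J)=A$ and
$q_2(A,J)=A'$ to the moduli scheme. They are finite, since a
$p$-divisible group of dimension one over an algebraically closed field
has finitely many subgroups of a given order.

Let $\G'=\G/J$ and let $\psi:\G'\to\G$ be such that $\psi\phi=p$. The
maps induced by $\phi$ and $\psi$ between $\Lie\G$ and $\Lie\G'$ are
locally given by functions $x$ and $y$ with $xy=p$. By the theory of
local models \cite[Chap.~3]{RZ}, the scheme $\X_0$ is \'etale locally
isomorphic to the scheme of pairs of rank one quotients of
$\ZZ_p^{n+1}$ compatible with the maps
$\operatorname{diag}(p,1,\dots,1)$ and
$\operatorname{diag}(1,p,\dots,p)$. Where $x$ and $y$ both vanish, the
latter scheme has the charts $\ZZ_p[x,y,t_2,\dots,t_n]/(xy-p)$, and it
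is smooth elsewhere. Hence $\X_0$ is regular, and its special fibre is
the union of the two smooth varieties
$$
Y_1=\{x=0\}\qquad\text{and}\qquad Y_2=\{y=0\}\;,
$$
which meet transversally along $D=Y_1\cap Y_2$.

On $Y_1$, the group $J$ is the kernel of Frobenius in $\G$, and $\phi$
is the Frobenius isogeny of $A$. Hence
\begin{equation}\label{eq:frob}
q_1:Y_1\xrightarrow{\ \sim\ }\ov X\qquad\text{and}\qquad
q_2=\Fr\circ\,q_1\ \text{ on }Y_1\;.
\end{equation}
On $Y_1$, the map $\psi$ is the Verschiebung. Thus $q_1$ identifies $D$
with the divisor of the Hasse invariant of $\G$, a section of
$\omega^{p-1}$ on $\ov X^c$. The semiabelian varieties on the boundary
are ordinary, because $p$ splits and their abelian parts have definite
signature. Hence $D$ is projective and disjoint from the boundary.

The group $\Ga$ is transitive on the lines, and on the hyperplanes, of
$\Lambda/\pp\Lambda$. Therefore, if the correspondence is formed over
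the whole moduli scheme, both $q_1^{-1}(\X)$ and $q_2^{-1}(\X)$ have
connected complex fibres, and are connected by flatness. They both
contain $Y_1$, hence they are equal. In particular, $q_2$ maps $\X_0$
to $\X$.

Over $\CC$, we have $\X_0(\CC)=\Ga_0\backslash\hnc$, where $\Ga_0$ is
the stabiliser of a line in $\Lambda/\pp\Lambda$. The map $q_1$ is the
natural projection, and $q_2$ is induced by a unitary similitude
$g_\iota$ of $V$ such that
\begin{equation}\label{eq:neighbour}
g_\iota^{-1}\Lambda_\pp\ \text{ contains }\ \Lambda_\pp\
\text{ with index }p\;.
\end{equation}

\begin{lemm}\label{lem:Y}
The variety $Y_2$ has a smooth projective compactification $Y$ such
that $q_2$ extends to a finite map $Y\to\ov X^c$ of degree $f_n$,
\'etale outside $D$, and $K_Y=q_2^*K_{\ov X^c}+(n-1)D$. With
$\eta=q_2^*\,\omega$, we have
$$
\eta^n=f_n\,w\qquad\text{and}\qquad
D^2\cdot\eta^{n-2}=-(p-1)^2p^{n-2}\,w\;.
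$$
\end{lemm}

\begin{proof}
The condition $y=0$ says that $\psi$ factors through the Frobenius of
$\G'$. Equivalently, the kernel $J^\vee$ of
$\phi^\vee:\G'^\vee\to\G^\vee$ is killed by Frobenius. Such subgroups of
order $p$ correspond to the lines in $\Lie\G'^\vee$ which are stable
under the $p$-th power map.

Let $\mathscr L$ be the $\ov\pp$-part of the Lie algebra of the
semiabelian scheme, a vector bundle of rank $n$ on $\ov X^c$. Let $Y$
be the subscheme of the bundle of lines $l\subset\mathscr L$ on which
the $p$-th power map $l^{\otimes p}\to\mathscr L/l$ vanishes. Then
$q_2$ identifies $Y_2$ with the part of $Y$ above $\ov X$. On $Y$, the
$p$-th power map is a morphism $\lambda:l^{\otimes p}\to l$. On $Y_2$,
the group $J$ is locally given by the equation $u^p=\lambda u$. Its
cotangent module is thus the cokernel of $\lambda$, and it is also the
cokernel of $x$. Above the boundary, the $p$-th power map is bijective.
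Hence $D$ is the divisor of $\lambda$ on $Y$.

A first order deformation of $l$ in a fibre does not change its $p$-th
power. Hence $Y\to\ov X^c$ is \'etale where $\lambda\neq0$. In
particular, $Y$ is smooth and finite over $\ov X^c$. Above an ordinary
point, its points are the $f_n$ subgroups of order $p$ of $\mu_p^n$.
The normal bundle of $Y$ is $\Hom(l^{\otimes p},\mathscr L/l)$, and the
relative tangent bundle of the bundle of lines is
$\Hom(l,\mathscr L/l)$. The adjunction formula then gives $K_Y$.

Since $Y_1+Y_2$ is a principal divisor, the normal bundle of $D$ in
$Y_2$ is dual to its normal bundle $\omega^{p-1}$ in $Y_1$. By Equation
\eqref{eq:frob}, the restriction of $\eta$ to $D$ is $p\,\omega$. This
gives the last formula.
\end{proof}

\begin{lemm}\label{lem:connected}
\begin{enumerate}
\item[(1)] A connected finite \'etale cover of $\X_0\otimes W$ has a
connected special fibre and a geometrically connected generic fibre.
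\item[(2)] The divisor $D$, its preimage in $P$, and $Y$ are connected.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Such a cover is regular, hence irreducible. It has a $W$-point by
Hensel's lemma, so that its generic fibre is geometrically connected.
Consider the normalisation in this cover of the model of $X^*$ over
$W$. It is projective over $W$, hence has a connected special fibre by
Zariski's connectedness theorem. The special fibre of the cover is
obtained from it by removing finitely many closed points. The completed
local rings of the normalisation at these points are domains of
dimension $n+1\geq3$. By Grothendieck's connectedness theorem
\cite[Exp.~XIII, Thm.~2.1]{SGA2}, a hypersurface in the spectrum of such
a ring remains connected when the closed point is removed. This proves
the claim.

\medskip\noindent
(2) Suppose that the preimage of $D$ in $P$ is a disjoint union of
nonzero divisors $D_1$ and $D_2$. For the form defined by $\omega$, we
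then have $(D_1,D_2)=0$ and $(D_i,D_i)=(p-1)(D_i,\omega)>0$. This
contradicts the Hodge index theorem. Hence this preimage and $D$ are
connected. Since $Y_1\cup Y_2$ is connected by (1) and
$Y_1\cap Y_2=D$, the variety $Y_2$ is connected.
\end{proof}

Let $I$ be the scheme of isomorphisms of $\Phi$-torsors from $q_1^*P$
to $q_2^*P$. It is a finite \'etale cover of $\X_0$ of degree $|\Phi|$.
Since $P$ is defined over $\ZZ_p$, its Frobenius endomorphism gives an
isomorphism $P\simeq\Fr^*P$ over $\ov X$. By Equation \eqref{eq:frob},
this is a section $\alpha$ of $I$ over $Y_1$.

The restriction of $I$ to $Y_2$ extends to a finite \'etale cover of
$Y$. Indeed, the rational map $q_1$ from $Y$ to $\ov X^c$ is defined in
codimension one, and we may apply the purity of the branch locus. Let
$$
\pi:Z\to Y
$$
be the connected component of this cover which contains
$D'=\alpha(D)$.

\begin{prop}\label{prop:Q}
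There is a normal subgroup $Q_\iota$ of $\Phi$ with the following
properties.
\begin{enumerate}
\item[(1)] The fibre of $Z$ at any point $z\in D$ is
$\alpha_z\circ Q_\iota$.
\item[(2)] Modulo $Q_\iota$, the morphisms $\ga\mapsto\rho(\ga)$ and
$\ga\mapsto\rho(g_\iota\ga g_\iota^{-1})$ on $\Ga_0$ are conjugate.
\end{enumerate}
\end{prop}

In (1), the automorphism group of a fibre of $P$ is identified with
$\Phi$. This identification is well defined up to conjugation.

\begin{proof}
Fix $z\in D$ and trivialise the fibres of $q_1^*P$ and $q_2^*P$ at $z$
compatibly with $\alpha_z$. Let $\Sigma\subset\Phi\times\Phi$ be the
monodromy group of $q_1^*P\times q_2^*P$ over $Y_2$. By Lemma
\ref{lem:connected} (2), the monodromy group over $D$, as well as over
$Y_1$, is the whole diagonal. Hence $\Sigma$ contains the diagonal, so
that
$$
\Sigma=\{(s,t)\in\Phi\times\Phi\;:\;st^{-1}\in Q_\iota\}
$$
for a normal subgroup $Q_\iota$. This proves (1), first at $z$ and then
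at every point of the connected variety $D$.

The reductions of the structure group to $\Sigma$ over $Y_1$ and over
$Y_2$ agree at $z$, hence along $D$. Therefore $\Sigma$ is the
monodromy group over $Y_1\cup Y_2$. By Lemma \ref{lem:connected} (1),
it is conjugate to the monodromy group over $\X_0(\CC)$, which is
$\{(\rho(\ga),\rho(g_\iota\ga g_\iota^{-1})):\ga\in\Ga_0\}$. This
proves (2).
\end{proof}

\section{Totally geodesic hypersurfaces modulo $p$}
\label{sec:hodge}

The aim of this section is the following result.

\begin{prop}\label{prop:key}
There exists $c>0$, independent of $p$, $\iota$ and $v$, such that if
the good prime $p$ does not divide $m(v)$ and if $\delta(v)>c\,p$, then
$Q_\iota\subset\Phi_v$.
\end{prop}

We fix $v$ such that $p$ does not divide $m=m(v)$, and we write
$\delta=\delta(v)$. The product of $m$ and of the orthogonal projection
onto $Kv$ preserves $\Lambda$. It defines an endomorphism of $A$ over
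$S_v$. This leads us to the scheme $\N$ of pairs $(A,e)$, where $A$ is
a point of $\X$ and $e$ is a self-adjoint $\mathscr O_K$-linear
endomorphism of $A$ such that
$$
e^2=m\,e\,,\qquad \dim eA=\tfrac12[K:\QQ]\,,\qquad e(\Lie\G)=0\;.
$$
It is finite and unramified over $\X$, as is any scheme of
endomorphisms of fixed Rosati norm. In characteristic $p$, the
idempotent $e/m$ gives a decomposition $\G=\G_1\times\G_2$, where
$\G_1$ is \'etale of height $1$, and $\G_2$ has dimension $1$ and
height $n$. The deformations of $(A,e)$ are those of $\G_2$. Hence $\N$
is smooth of relative dimension $n-1$ over $\ZZ_p$. We denote its
special fibre by $\ov\N$.

The variety $S_v$ is a connected component of $\N(\CC)$. Let
$\mathscr S$ be the corresponding connected component of
$\N\otimes W$, and let $\ov S$ be its special fibre. Since $X^*-X$ is
finite and $n-1\geq1$, specialisation of cycles shows that $\ov S$ is
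nonempty and that $\omega^{n-1}$ has degree $\delta$ on the closure of
its image. Every connected finite \'etale cover of $\mathscr S$ has a
$W$-point, hence a geometrically connected generic fibre. Therefore
$\mathscr S(\CC)=S_v$, and $\Delta_v$ has dense image in the \'etale
fundamental group of $\mathscr S$.

\begin{lemm}\label{lem:birational}
The map $\ov\N\to\ov X$ is birational onto its image.
\end{lemm}

\begin{proof}
Let $\kappa$ be a separable closure of the function field of an
irreducible component of the image. Since the map is unramified, it
suffices to prove that the abelian variety $A$ over $\kappa$ has only
one endomorphism $e$ as above.

Suppose that $e'$ is another one. A self-adjoint idempotent is
determined by its image, so that $eA\neq e'A$. These abelian
subvarieties have the smallest dimension compatible with an action of
$\mathscr O_K$, hence their intersection is finite. The
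$\pp$-divisible group of $eA+e'A$ is therefore an \'etale subgroup of
height $2$ of $\G$. It embeds as a direct summand in the \'etale
quotient of $\G$, hence is a direct factor of $\G$. A complementary
factor has dimension $1$ and height $n-1$. The Kodaira--Spencer map of
$\G$ over $\kappa$ thus has rank at most $n-2$. But the
Kodaira--Spencer map is an isomorphism on $\ov X$, so that this rank is
$n-1$, a contradiction.
\end{proof}

Let $\N_0$ be the open and closed subscheme of
$\N\times_{\X,\,q_1}\X_0$ on which $eJ=0$. It has the same local
description as $\X_0$, with $\G_2$ in place of $\G$. The endomorphism
$e$ descends to $A'$. Hence $q_1$ and $q_2$ lift to maps
$\N_0\to\N$, which satisfy Equation \eqref{eq:frob} above $Y_1$.

The part of $\N_0$ above $Y_2$ is smooth of dimension $n-1$. The
pullback of $D$ to it is a divisor, which $q_1$ identifies with the
divisor of the Hasse invariant on $\ov\N$. Let $T$ be the union of
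those of its connected components which meet this divisor and which
$q_1$ maps into $\ov S$. By Lemma \ref{lem:birational}, the finite
unramified map $T\to Y_2$ is birational onto its image. We also denote
by $T$ the closure of this image, a reduced divisor on $Y$ with no
component contained in $D$ or in the boundary.

From now on, the form $(\cdot,\cdot)$ on $Y$ and on $Z$ is defined by
$\eta$ and by its pullback. We claim that
\begin{equation}\label{eq:T}
(T,D)=(p-1)\,p^{n-2}\,\delta\qquad\text{and}\qquad
(T,\eta)\leq f_{n-1}\,\delta\;.
\end{equation}
The first formula holds because the Hasse invariant has class
$(p-1)\,\omega$ and $\eta=p\,\omega$ on $D$. For the second one, note
that every component of $T$ meets $D$. Hence $q_2$ maps $T$ into
$\Fr(\ov S)$, a Galois conjugate of $\ov S$, which has degree $\delta$.
This map is generically unramified by Lemma \ref{lem:Y}. An ordinary
point has at most $f_{n-1}$ preimages, since the line $l$ has to lie in
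the summand of rank $n-1$ of $\mathscr L$ killed by $e$.

Let $T'$ be the union of the connected components of $T\times_YZ$ which
meet the preimage of $D'$. The next lemma is where the congruence
kernel of $\Delta_v$ enters.

\begin{lemm}\label{lem:degree}
Let $k=|Q_\iota|$ be the degree of $\pi$. If
$Q_\iota\not\subset\Phi_v$, then $T'$ has degree at most $k-1$ over
every connected component of $T$.
\end{lemm}

\begin{proof}
Let $z$ be a point of $T$ above $D$. Every point of the fibre $T'_z$ is
obtained by transporting $\alpha_{z'}$ along an \'etale path $\sigma$
in $T$, from some point $z'$ above $D$ to $z$. The path $q_2\sigma$ in
$\ov\N$ goes from $\Fr(q_1z')$ to $\Fr(q_1z)$. Since $\Fr$ is a
universal homeomorphism, we have $q_2\sigma=\Fr(\sigma')$ for a path
$\sigma'$ from $q_1z'$ to $q_1z$. Let
$\tau=\sigma'\circ(q_1\sigma)^{-1}$, which is a loop in $\ov S$.
Writing $P(\cdot)$ for the transport in $P$, the transport of
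$\alpha_{z'}$ is
$$
P(q_2\sigma)\circ\alpha_{z'}\circ P(q_1\sigma)^{-1}
=\alpha_z\circ P(\tau)\;.
$$

Let $M$ be given by Lemma \ref{lem:volume} (3). The same formula holds
with the \'etale cover $A[M]$ in place of $P$. In this case, $\alpha$ is
induced by the Frobenius isogeny. It is therefore the restriction of
the isomorphism $\phi:q_1^*A[M]\to q_2^*A[M]$, which is defined on all
of $T$ and is hence invariant under transport. It follows that $\tau$
acts trivially on $A[M]$.

The monodromy group of $P\times A[M]$ over $\mathscr S$ is that of
$\Delta_v$. Hence all the elements $P(\tau)$ belong to one conjugate of
$\rho(\Delta_v\cap\Ga(M))=\Phi_v$. If $T'_z$ were the whole fibre
$\alpha_z\circ Q_\iota$ of $Z$, the normal subgroup $Q_\iota$ would
thus be contained in $\Phi_v$.
\end{proof}

The map from $T'$ to $Z$ is again birational onto its image. We also
denote by $T'$ the closure of this image, a reduced divisor on $Z$.

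\begin{lemm}\label{lem:selfint}
We have $(T',T')\geq-\,n(a+2)\,k\,p^{n-1}\,\delta$.
\end{lemm}

\begin{proof}
The morphism $Z\to\PP^r$ defined by $a\eta$ is quasi-finite outside the
boundary, and unramified at the generic points of $T'$. By Bertini's
theorem for unramified maps, the intersection $B$ of $T'$ with the
preimages of $n-2$ general hyperplanes is a generically smooth curve
with no component in the boundary. It is a local complete intersection,
hence it is reduced. Thus $\chi(\mathscr O_B)$ is at most the number of
its irreducible components, which is at most $a\,\eta\cdot B$. The
adjunction formula
$$
-2\chi(\mathscr O_B)=\big(K_Z+T'+(n-2)\,a\,\eta\big)\cdot B
$$
gives $-(T',T')\leq(K_Z,T')+na\,(T',\eta)$.

By Lemma \ref{lem:Y}, the class $K_Z$ is numerically equivalent to the
pullback of $(n+1)\eta+(n-1)D-q_2^*\partial$. Since $\pi_*T'\leq kT$,
we obtain
$$
-(T',T')\leq k\,\big((n+1+na)(T,\eta)+(n-1)(T,D)\big)\;.
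$$
Both $(T,\eta)$ and $(T,D)$ are at most $p^{n-1}\delta$ by Equation
\eqref{eq:T}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Assume that $Q_\iota\not\subset\Phi_v$. For every divisor $B$ on $Z$,
let $B^\perp=B-\frac1k\,\pi^*\pi_*B$. This class is orthogonal to
$\eta$, and
$$
(B_1^\perp,B_2^\perp)=(B_1,B_2)-\tfrac1k\,(\pi_*B_1,\pi_*B_2)\;.
$$
We estimate the three products of $T'^\perp$ and $D'^\perp$.

By the definition of $T'$, the pullback of $D'$ to $T'$ maps
isomorphically onto the pullback of $D$ to $T$. Hence
$(T',D')=(T,D)$. By Lemma \ref{lem:degree}, we have
$\pi_*T'\leq(k-1)T$. Therefore
$$
(T'^\perp,D'^\perp)\;\geq\;\tfrac1k\,(T,D)
=\tfrac1k\,(p-1)\,p^{n-2}\,\delta\;.
$$
Since $\pi$ is \'etale and $D'$ is a section over $D$, we have
$(D',D')=(D,D)$. By Lemma \ref{lem:Y},
$$
-(D'^\perp,D'^\perp)\;\leq\;(p-1)^2\,p^{n-2}\,w\;.
$$
By the Hodge index theorem on $Y$, by Equation \eqref{eq:T}, and since
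$f_n\geq p\,f_{n-1}$ and $f_{n-1}\leq2\,p^{n-2}$, we have
$$
(\pi_*T',\pi_*T')\leq\frac{(k\,f_{n-1}\,\delta)^2}{f_n\,w}
\leq\frac{2\,k^2\,p^{n-3}\,\delta^2}{w}\;.
$$
With Lemma \ref{lem:selfint}, this gives
$$
-(T'^\perp,T'^\perp)\;\leq\;n(a+2)\,k\,p^{n-1}\,\delta
+\frac{2\,k\,p^{n-3}\,\delta^2}{w}\;.
$$

Since $Z$ is connected, the Hodge index theorem on $Z$ gives the
Cauchy--Schwarz inequality
$(T'^\perp,D'^\perp)^2\leq(T'^\perp,T'^\perp)(D'^\perp,D'^\perp)$.
Substituting the three estimates and simplifying, we obtain
$$
1\;\leq\;k^3\Big(\frac{n(a+2)\,w\,p}{\delta}+\frac2p\Big)\;.
$$
As $k\leq|\Phi|$ and $p>4|\Phi|^3$, this implies that
$\delta\leq2n(a+2)\,w\,|\Phi|^3\,p$. The result follows with
$c=2n(a+2)\,w\,|\Phi|^3$.
\end{proof}

\section{Hecke invariant quotients of the congruence kernel}
\label{sec:central}

Let $\widehat G$ be the completion of $G(\QQ)$ for the topology defined
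by its arithmetic subgroups. By strong approximation, there is an exact
sequence
$$
1\longrightarrow C\longrightarrow\widehat G\longrightarrow
G(\Af)\longrightarrow1\;,
$$
where the profinite group $C$ is the {\it congruence kernel}. We use
two known results.
\begin{itemize}
\item The group $G(\QQ)$ has no proper noncentral normal subgroup
\cite[Thm.~9.5]{PlR}.
\item The group $C$ has no nontrivial $\widehat G$-invariant continuous
character. Indeed, since $G(\QQ)$ is perfect, the group of these
characters is the metaplectic kernel \cite[\S3.4]{PR2}. It is trivial
because $\SU(n,1)$ is not topologically simply connected
(\cite{PR1}, see \cite[Thm.~3]{PR2}).
\end{itemize}

\begin{prop}\label{prop:central}
Let $\Pi$ be a set of good primes which meets every set of good primes
of positive natural density. Let $\Theta$ be a normal subgroup of
$\Phi$ containing $Q_\iota$ for all $p\in\Pi$ and all
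$\iota:E\to\QQ_p$. Then $\Theta=\Phi$.
\end{prop}

\begin{proof}
Otherwise, we may enlarge $\Theta$ so that $\ov\Phi=\Phi/\Theta$ is
simple. By (a), the morphism $\rho$ maps $C$ onto $\ov\Phi$. Let $C_1$
be the kernel. Its normaliser in $\widehat G$ contains the closure of
$\Ga$, hence is the preimage of an open subgroup $U$ of $G(\Af)$. We
prove in three steps that $U=G(\Af)$.

\medskip\noindent{\it Step 1: the primes in $\Pi$.}
Let $p\in\Pi$. By Proposition \ref{prop:Q} (2), conjugation by
$g_\iota$ preserves $C_1$, hence preserves $U$. Therefore $U$ contains
both $\SL(\Lambda_\pp)$ and $\SL(g_\iota^{-1}\Lambda_\pp)$. By Equation
\eqref{eq:neighbour}, these are distinct maximal subgroups of the
factor $\SL_{n+1}(K_\pp)$ of $G(\QQ_p)$, and they generate it. Varying
$\iota$ and $p$, we see that $U$ contains the restricted product
$G_\Pi$ of the groups $G(\QQ_p)$ for $p\in\Pi$.

Since $G_\Pi$ is normal, its preimage $\widehat G_\Pi$ normalises every
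conjugate of $C_1$. We replace $\widehat G$ and $C$ by their quotients
by the intersection of these conjugates. As $G_\Pi$ has no proper open
subgroup of finite index, $\widehat G_\Pi$ acts by inner automorphisms
on each quotient $C/gC_1g^{-1}$. If $\ov\Phi$ is abelian, it hence
centralises $C$. If not, $C$ is the direct product of these distinct
simple quotients, and $\widehat G_\Pi$ acts on $C$ by inner
automorphisms.

Let $R$ be the centraliser of $C$ in $\widehat G_\Pi$, and let
$s=|\ov\Phi|$. In both cases, $R$ is normal in $\widehat G$ and maps
onto $G_\Pi$, and $R\cap C$ is central in $R$, of exponent dividing
$s$.

\medskip\noindent{\it Step 2: centralisers of rational elements.}
We claim that there exists $b\geq1$ with the following property. If
$\ga\in G(\QQ)$ is regular semisimple and if the torus $H$ is its
centraliser in $G$, then every $b$-th power in $H(\Af)$ lifts to an
element of $\widehat G$ commuting with $\ga$.

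Let $H_\Pi=H(\Af)\cap G_\Pi$. If $u\in R$ has its image in $H_\Pi$,
then $\ga u\ga^{-1}u^{-1}$ belongs to $R\cap C$, so that $\ga$ commutes
with $u^s$. The image in $G(\Af)$ of the centraliser of $\ga$ is closed,
since $C$ is compact, and it contains $H(\QQ)$. Hence it contains the
$s$-th powers of the elements of the closure of $H(\QQ)H_\Pi$.

Let $F$ be the compositum of $E$ and of the splitting field of $H$. It
is Galois over $\QQ$, of degree bounded independently of $H$. The
subgroup generated by $F^\times$ and by the id\`eles supported above
$\Pi$ is dense in the finite id\`eles of $F$. Otherwise, class field
theory would give a nontrivial finite abelian extension $F'$ of $F$ in
which all the places above $\Pi$ split completely. But by Chebotarev's
theorem, the good primes which split completely in $F$ and not in $F'$
have positive natural density. One of them lies in $\Pi$, a
contradiction.

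Since $H$ splits over $F$, we may apply the norm map from $F$ to $\QQ$
to this density statement. It shows that the closure of
$H(\QQ)H_\Pi$ contains all the $[F:\QQ]$-th powers in $H(\Af)$. This
proves the claim.

\medskip\noindent{\it Step 3: the other primes.}
Let $\ell$ be a prime, let $g\in G(\QQ_\ell)$ be regular semisimple,
and let $z\in C$. Choose regular elements $t_j$ of the centraliser of
$g$ in $G(\QQ_\ell)$ which tend to $1$, with lifts $\tilde t_j$ tending
to $1$ in $\widehat G$. Choose $\ga_j\in G(\QQ)$ close to
$z\,\tilde t_j$. If it is close enough, then $\ga_j$ tends to $z$, it is
regular semisimple, and it commutes in $G(\QQ_\ell)$ with
$u_jgu_j^{-1}$ for some $u_j$ tending to $1$. The last point holds
because the conjugation map is open at the regular elements of a
maximal torus.

By Step 2, some lift of $u_jg^bu_j^{-1}$ commutes with $\ga_j$. Since
$C$ is compact, we may pass to the limit. We obtain a lift of $g^b$
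which commutes with $z$. Hence any lift of $g^b$ preserves each
conjugacy class of $C$, and in particular normalises $C_1$.

The elements $g^b$ generate a normal subgroup of $G(\QQ_\ell)$ whose
projection to each almost simple factor is noncentral. These factors
are simply connected, and isotropic since $n+1\geq3$. They thus have no
proper noncentral normal subgroup \cite[\S7.2]{PlR}. Therefore $U$
contains $G(\QQ_\ell)$ for every $\ell$. Being open, it is equal to
$G(\Af)$.

\medskip
We have proved that $C_1$ is normal in $\widehat G$. The group $G(\QQ)$
has no nontrivial finite quotient, hence acts trivially on
$C/C_1=\ov\Phi$. By density, so does $\widehat G$. Thus $\ov\Phi$ is
abelian, and it gives a nontrivial invariant character of $C$. This is
a contradiction.
\end{proof}

\section{The finiteness theorem and its consequences}
\label{sec:end}

\begin{proof}[Proof of Theorem \ref{theo:main}]
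We keep the assumptions of Section \ref{sec:setup}. If the theorem
fails, Lemma \ref{lem:volume} (1) gives a proper subgroup $\Psi$ of
$\Phi$ and vectors $v_j$ such that $\Phi_{v_j}=\Psi$ and
$\delta(v_j)\to\infty$. Let $\Theta$ be the largest normal subgroup of
$\Phi$ contained in $\Psi$.

Let $\Pi$ be the set of good primes $p$ for which there exists $j$ such
that $p$ does not divide $m(v_j)$ and $p<\delta(v_j)/c$. By Lemma
\ref{lem:volume} (2), it contains all the good primes less than
$\delta(v_j)/c$, with at most $c_0+\log_2\delta(v_j)$ exceptions. Hence
it meets every set of good primes of positive natural density. By
Proposition \ref{prop:key}, we have $Q_\iota\subset\Theta$ for all
$p\in\Pi$ and all $\iota$. Proposition \ref{prop:central} gives
$\Theta=\Phi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:geom}]
Let $\Ga\subset\PU(n,1)$ be the fundamental group of the manifold.
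Complex hyperplanes are maximal proper totally geodesic subspaces.
Hence $\Ga$ is arithmetic by \cite{BFMS,BU}. It is defined by a central
simple algebra of degree $n+1$ over a CM field $K$, with an involution
of the second kind.

Consider one of the hypersurfaces. By the Borel density theorem, the
commutant of its group in $M_{n+1}(\CC)$ is $\CC\times\CC$, with
idempotents of ranks $1$ and $n$. This commutant is defined over $K$.
So is each idempotent, since their ranks differ. The algebra is
therefore split, $\Ga$ is of simplest type, and each hypersurface is
defined by a vector $v\in V$.

By \cite{Bor}, the group $\Ga$ consists of rational points of the
adjoint group of $G$. The intersection $\Ga_1$ of the finitely many
$\Ga$-conjugates of $\Ga(3)$ is thus a congruence subgroup of $G(\QQ)$
normalised by $\Ga$. We identify it with its image in $\PU(n,1)$. The
lattice $\Ga\,\Ga_1$ has finitely many conjugacy classes of elements of
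finite order. Hence, for almost all $v$, the stabiliser in $\Ga\,\Ga_1$
of the hyperplane of $v$ acts faithfully on it. For such a vector $v$,
if the hypersurface is congruence, then $\Ga$ contains
$G_v(\QQ)\cap\Ga(M)$ for some $M$.

We apply Theorem \ref{theo:main} to the action of $\Ga_1$ on the finite
set $\Ga_1/(\Ga_1\cap\Ga)$. For infinitely many orbits of lines $Kv$,
the group $\Phi_v$ fixes the trivial coset. Hence $\Phi_{\Ga_1}$ fixes
it, which means that $\Ga$ contains $\Ga(M)$ for some $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:lefschetz}]
In (1), the subgroup $\Phi_\Ga$ is normal and nontrivial, hence equal
to $\Phi$, and Theorem \ref{theo:main} applies. The first claim of (2)
follows from (1), since $H^1(\Ga,\FF_\ell)$ is finite. The closure of
$\Ga$ in $G(\Af)$ is compact and open, hence has a finite
abelianisation. If $\ell$ does not divide its order, there is no
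nontrivial congruence morphism from $\Ga$ to $\FF_\ell$.
\end{proof}

Applying Theorem \ref{theo:main} successively to $\Ga$, to a hyperplane
subgroup, and so on, we obtain the following result in every dimension.

\begin{coro}
For every morphism $\rho$ from $\Ga$ to a finite group $\Phi$, there is
an arithmetic $\CC$-Fuchsian subgroup of $\Ga$ whose congruence kernel
maps onto $\Phi_\Ga$. \qed
\end{coro}

\begin{rema}
The exceptions in Theorem \ref{theo:main} cannot be avoided. Assume that
$K$ is not quadratic, so that the quotients are compact, and let $s_v$
be the complex reflection of order two defined by $v$. By
\cite{Kaz,Shi}, some congruence quotient carries a nonzero harmonic
$1$-form $\theta$ with rational periods. The $G(\QQ)$-conjugates of
$s_v$ generate a dense subgroup of $\PU(n,1)$. After translating
$\theta$ by an element of $G(\QQ)$, we hence have
$s_v^*\theta\neq\theta$. The periods of $\theta-s_v^*\theta$ define a
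morphism from a congruence subgroup onto an infinite cyclic group,
which is trivial on the stabiliser of $Kv$. Its reduction modulo a
large prime satisfies $\Phi_v=1$ and $\Phi_\Ga\neq1$.
\end{rema}

\end{document}
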